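\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amscd}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\Fq}{\Phi_{\rm qu}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
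\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Local Quantum Cohomology and Algebraic Mirror Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Konishi and Minabe asked that local quantum cohomology, with its mixed Frobenius
structure, be recovered from the variation of mixed Hodge structure of a mirror family.
We construct a mirror family for every projective crepant resolution of an isolated
Gorenstein threefold singularity, with no toric hypothesis.
It is an algebraic family of semi-abelian varieties whose periods are given by
the genus zero Gromov--Witten invariants.
Thus the local quantum cohomology converges, the quantum connection on
the cohomology of positive degree is a Gauss--Manin connection,
and the expected Seiberg--Witten integrable system exists.
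The family arises as a limit of an algebra of Donaldson--Thomas series.
\end{abstract}
\maketitle

\section{Introduction}
We take up the problem with which the paper \cite{KM} of Konishi and Minabe ends,
and treat it for local Calabi--Yau threefolds in general.

\subsection{A mirror family}
By \cite{KM}, the local quantum cohomology of a concave vector bundle
carries a mixed Frobenius structure (MFS). For the canonical bundle of a toric
del Pezzo surface, it is asked in \cite[\S 6.4]{KM} whether this structure comes from
the variation of mixed Hodge structure attached to the mirror curves.
Outside toric geometry there is a more basic question. No recipe for a mirror is available
in general, and one would like to know whether a mirror exists at all.

We show that it does. Let $Y$ be a projective crepant resolution of an isolated
Gorenstein threefold singularity, let $t$ be its K\"ahler parameter, and
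let $\Fq$ be the generating function of its genus zero Gromov--Witten invariants.
A curve class $\beta$ and a compact divisor $F$ give the functions
$$
t_{\beta}=t\cdot\beta~,\qquad \Pi_F=\tfrac12\, t^2\cdot F+\partial_F\Fq~.
$$
Our main result (Theorem \ref{thm:main}) is that $\Pi_F$ converges, and that
{\it the quotient of the cotangent bundle of the $t$-space by the lattice spanned by
the forms $2\pi i\,dt_{\beta}$ and $d\Pi_F$ is, locally, part of an algebraic family
of semi-abelian varieties over an algebraic variety of the same dimension as the $t$-space}.
The symplectic form is algebraic as well.
Hence the quantum connection on $H^{2}\oplus H^4$ extends to
a global variation of mixed Hodge structure of geometric origin, with
integral monodromy (Corollary \ref{cor:main}).
Its weight filtration is the Frobenius filtration (\S \ref{sec:MFS}).

The point of the theorem is algebraicity. Any convergent potential with the right
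positivity defines an analytic family of this kind (cf. \cite{DM}).

\subsection{Known cases}
In physics, $Y$ defines a five-dimensional field theory \cite{IMS}, whose compactification
on a circle is expected to be governed by an algebraic integrable system with prepotential
$t^3/6+\Fq$ \cite{KKV,Nekrasov}. Theorem \ref{thm:main} confirms this expectation.
For toric $Y$ the system comes from the explicit mirror curves \cite{CKYZ},
whose mixed Hodge theory is studied in \cite{KM10}. In toric cases
Shamoto \cite{Shamoto} constructed a MFS on the B-model,
and Mochizuki \cite{Mochizuki} compared the two sides as mixed TEP-structures.
Explicit curves have also been proposed in various non-toric examples, such as
local del Pezzo surfaces \cite{ES}.
The proofs known to us start from a candidate mirror and compute both sides.
Here the mirror is built from $Y$ itself, and no invariant has to be computed.

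\subsection{Mirror family from Donaldson--Thomas theory}
To a vector bundle $V$ on $Y$ we attach a series $\sZ_V$ which counts
the torsion-free sheaves agreeing with $V$ off the exceptional locus
(\S\S \ref{sec:modifications}, \ref{sec:partition}).
These series generate a Poisson algebra, on which the Hamiltonian vector field of
$\log\sZ_{\cL}$ is locally finite for every line bundle $\cL$.
This has two consequences. First, it limits the cancellations between the series,
and so forces algebraic relations among them (\S \ref{sec:bound}).
Second, it gives their ratios a limit as the string coupling tends to zero,
and the limits are abelian functions with the required periods (\S \ref{sec:limit}).
In \S \ref{sec:family} we recover the mirror family from the field
which these functions generate.

The series $\sZ_{\cO}$ is a dual partition function in the sense of
Nekrasov and Okounkov \cite{NO}. In toric geometry such functions are expected
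to be cluster variables and to degenerate to theta functions \cite{BGM}.
Our $\sZ_V$ and Proposition \ref{prop:exchange} are modeled on
the cluster character and its multiplication formula \cite{CC,CK},
with the Behrend function identities of Joyce and Song \cite{JS} as input.
The idea of extracting Seiberg--Witten geometry from bilinear relations
is due to Nakajima and Yoshioka \cite{NY}. Their blowup equations are conjectured for
general local Calabi--Yau threefolds \cite{HSW} (see \cite{FGZ,Zhao} for recent progress),
but are not used here. The link with Gromov--Witten theory is Pardon's theorem \cite{Pardon}.

\subsection{Conventions}
(1) We write $\hom$ and $\ext^i$ for the dimensions of $\Hom$ and $\Ext^i$.
\\
(2) Integrals of constructible functions are taken with respect to the
Euler characteristic. Series are integrated coefficientwise.

\section{Local quantum cohomology}
\subsection{Notations}
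Let $Y$ be a smooth complex threefold with trivial canonical bundle. We assume that there is
a projective birational morphism $f:Y\to Y_{\rm aff}$ onto a normal affine variety
which is an isomorphism outside one point $0$.
Then every compact curve of $Y$ lies in $Y_0=f^{-1}(0)$.
Nothing below changes when $Y_{\rm aff}$ is replaced by an affine \'etale
neighborhood of $0$, and we make such replacements freely.

For a coherent sheaf on $Y$, the groups $H^1$ and $H^2$ are finite-dimensional and $H^3=0$.
By the Grauert--Riemenschneider theorem, $H^1(\cO)=H^2(\cO)=0$.
Let $P=H^2(Y_0,\Z)/{\rm torsion}$ and let $\rho$ be its rank.
By the exponential sequence and Artin approximation, we may assume
that each element of $P$ is the class of a line bundle on $Y$.
Curve classes lie in the dual lattice $P^{\vee}$.

Let $E_1,\ldots,E_r$ be the compact prime divisors of $Y$,
and put $E=\sum E_i$ and $L=\bigoplus\Z E_i$.
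Mumford's negativity theorem, applied to hyperplane sections, gives
\begin{equation}\label{negativity}
\omega\cdot F^2<0\qquad(\omega\in P_{\R}\text{ ample},~0\neq F\in L_{\R})~.
\end{equation}
In particular $L\subset P$. For $F\in L$ and $D\in P$
we regard the product $FD$ as an element of $P^{\vee}$.

For $t\in P_{\C}$ put $t_{\beta}=t\cdot\beta$ and $q^{\beta}=e^{t_{\beta}}$, and let
$\partial_D$ be the derivative in the direction $D$.
With $N_{\beta}$ the genus zero Gromov--Witten invariants of $Y$, put
\begin{equation}
\Fq=\sum_{\beta\neq0}N_{\beta}\,q^{\beta}~,\qquad
\Pi_F=\tfrac12\,t^2\cdot F+\partial_F\Fq\quad(F\in L)~.
\end{equation}
The even cohomology of $Y_0$ is
$H_{\C}=H^0\oplus H^2\oplus H^4=\C\oplus P_{\C}\oplus L^{\vee}_{\C}$.
The local quantum product is the graded product on $H_{\C}$ given by
\begin{equation}\label{product}
(D\circ D')(F)=\partial_D\partial_{D'}\Pi_F\qquad(D,D'\in P_{\C},~F\in L)~,
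\end{equation}
and the quantum connection is $\nabla_D=\partial_D+D\circ$.

\subsection{The main theorem}
\begin{theorem}\label{thm:main}
The series $\partial_F\Fq$ converge absolutely when $-\mathrm{Re}\,t$
is sufficiently ample. Moreover there exist
\begin{itemize}
\item a smooth complex algebraic variety $\mathcal{M}$ of dimension $\rho$,
\item a semi-abelian scheme $\pi:\mathcal{G}\to\mathcal{M}$ of constant toric rank $\rho-r$,
\item an isomorphism of algebraic vector bundles $\Lie\mathcal{G}\cong T^*\mathcal{M}$, and
\item a holomorphic open embedding $\mu:U\to\mathcal{M}$ (the mirror map)
of a nonempty open subset $U\subset P_{\C}$ of the domain of convergence,
\end{itemize}
such that, for $t\in U$, the period lattice of $\mathcal{G}_{\mu(t)}$ in
$T^*_{\mu(t)}\mathcal{M}=T_t^*U$ is
$$
\{\,2\pi i\,dt_{\beta}+d\Pi_F\mid\beta\in P^{\vee},~F\in L\,\}~.
$$
\end{theorem}

The proof is completed in \S \ref{sec:proof}.

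\begin{corollary}\label{cor:main}
The quantum connection on $H^2\oplus H^4$ is the pull-back by $\mu$ of
the Gauss--Manin connection of $R^1\pi_*\Z$. The Hodge filter $F^1$ is $H^2$,
and the weight filter $W_1$ is $L_{\C}\oplus H^4$.
The quantum connection on all of $H_{\C}$ is the pull-back of
an algebraic connection on $\mathcal{M}$ with regular singularities.
\end{corollary}
\begin{proof}
Send $(D,\phi)\in H^2\oplus H^4$ to the functional on the period lattice
which takes the value $2\pi i\,D\cdot\beta+\partial_D\Pi_F+\phi(F)$
on $2\pi i\,dt_{\beta}+d\Pi_F$.
This is an isomorphism onto $H^1(\mathcal{G}_{\mu(t)},\C)$,
and it is horizontal by eq.\eqref{product}.
The invariant one-forms are the functionals with $\phi=0$.
The subspace $W_1$ is the annihilator of the periods of the toric part,
which are the $2\pi i\,dt_{\beta}$ with $\beta\cdot L=0$.
Finally, $\nabla 1$ is the identity map of $T\mathcal{M}\cong F^1$, which is algebraic,
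and an extension of regular connections is regular.
\end{proof}

\section{Modifications of vector bundles}\label{sec:modifications}
\subsection{Charges}
Let $\Gamma=\Z\oplus P\oplus P^{\vee}_{\Q}\oplus\Q$. We write its elements as
$\gamma=(m,D,\beta,n)$ and call $m$ the rank. The skew form
\begin{equation}
\langle\gamma,\gamma'\rangle=nm'-mn'+D\cdot\beta'-D'\cdot\beta
\end{equation}
is invariant under the action of $F\in L$ given by
\begin{equation}\label{twist}
\tau_F\gamma=\Big(m,~D+mF,~\beta-FD-\frac{m}{2}F^2,~
n+F\cdot\beta-\frac12F^2D-\frac{m}{6}F^3\Big)~.
\end{equation}
A {\it weight} is a linear function $\ell(\gamma)=\omega\cdot\beta+\eta\cdot D$
with $\omega\in P_{\R}$ ample and $\eta\in P^{\vee}_{\R}$. We write $\ell=(\omega,\eta)$.

Call a coherent sheaf $T$ {\it compact} if its support lies in $Y_0$. Its charge is
$$
\gamma(T)=\big(0,~\ch_1T,~-\ch_2T,~-\ch_3T-c_2(Y)\ch_1T/24\big)~.
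$$
Let $\Gamma_c\subset\Gamma$ be the lattice spanned by these charges.
A {\it charge} of a vector bundle $V$ of rank $m$ is any element
$\gamma(V)=(m,c_1(V),\beta,n)$ such that
$\beta\cdot E_i=-(\ch_2V+m\,c_2(Y)/24)\cdot E_i$ for all $i$.
From now on bundles come with a chosen charge. Charges add in extensions,
and $V(F)$ has the charge $\tau_F\gamma(V)$. By the Riemann--Roch theorem,
$$
\chi(V,T)=\langle\gamma(V),\gamma(T)\rangle~,\qquad
\chi(T,T')=\langle\gamma(T),\gamma(T')\rangle~,
$$
and $\gamma(V(F))-\gamma(V)=\gamma(V(F)/V)$ for effective $F$.
Thus $\tau_F-1$ maps the charges of bundles and of compact sheaves into $\Gamma_c$.
As $(\tau_F-1)^4=0$, every such charge $\gamma$ satisfies
\begin{equation}\label{parity}
\tau_B\gamma-\gamma\in2\Gamma_c\qquad(B\in4L)~.
\end{equation}
We fix a charge $\gamma_0=(1,0,\beta_0,0)$ of $\cO$, and put
$\alpha_F=\tau_F\gamma_0-\gamma_0$. Then $\ell(\alpha_F)=\eta\cdot F-\frac12\omega\cdot F^2$.

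Let $\Sigma$ be the set of $\beta\in P_{\Q}^{\vee}$ with $\beta\cdot E_i\in\Z_{\geq0}$ for all $i$.
It is Zariski dense in $P^{\vee}_{\C}$.
For $\beta\in\Sigma$, choose a smooth closed curve $C\subset Y$ which meets each $E_i$
transversally in $\beta\cdot E_i$ general points and does not meet $Y_0$ elsewhere.
This is possible over an \'etale neighborhood of $0$,
and we may assume that the normal bundle $N_C$ is trivial.
Since $H^1(\cO)=H^2(\cO)=0$, we have $\Ext^1(I_C,\cO)=H^0(\det N_C)$.
A nowhere vanishing section gives, by the Serre construction, a vector bundle
\begin{equation}\label{serre}
0\longrightarrow\cO\longrightarrow V_{\beta}\longrightarrow I_C\longrightarrow0~,
\qquad\gamma(V_{\beta})=2\gamma_0+(0,0,\beta,0)~.
\end{equation}
A bundle is {\it admissible} if it is an iterated extension of line bundles
and bundles $V_{\beta}$, which we call its constituents.

\subsection{Boundedness}
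\begin{definition}
A {\it modification} of a torsion-free sheaf $V$ is a torsion-free coherent sheaf $J$
together with an identification of $J$ and $V$ on $Y\setminus Y_0$.
\end{definition}
If $V$ is a bundle, then $J$ is a subsheaf of $V(*E)=\bigcup_{B\in L}V(B)$.
We put $\gamma(J)=\gamma(V(B))-\gamma(V(B)/J)$ for any $B$ with $J\subset V(B)$.

\begin{lemma}\label{lem:vanishing}
Let $V$ be a vector bundle and $J$ a coherent sheaf.
\\
{\rm (i)} $\Ext^2(V,J)$ is dual to $\Hom(J,V(*E)/V)$.
\\
{\rm (ii)} There is $B_0\in4L$ with positive coefficients, depending only on $Y$, such that
$\Ext^2(V(kB_0),J)=0$ for $k\gg0$, uniformly for $J$ in a bounded family.
\end{lemma}
\begin{proof}
We may assume that $V=\cO$. By the theorem on formal functions,
$H^2(J)=\varprojlim H^2(J|_B)$ over the effective $B\in L$,
since sheaves supported on curves do not affect $H^2$.
The dualizing sheaf of $B$ is $\cO_B(B)$, and $\varinjlim\cO_B(B)=\cO(*E)/\cO$.
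This proves (i).

Let $A$ be very ample. The matrix $(A\cdot E_i\cdot E_j)$ is negative definite
with non-negative off-diagonal entries. So there is $B_0\in4L$ with positive coefficients
and $A\cdot B_0\cdot E_i<0$ for all $i$.
As $H^2$ is right exact, it suffices to treat $J=\cO(-jA)$.
Put $M=jA+kB_0$, with $k$ so large that $A\cdot M\cdot E_i\leq0$ for all $i$.
By (i) we must show that $H^0(\cO_B(B+M))=0$ for effective $B\neq0$.
By eq.\eqref{negativity}, $B$ has a component $E_i$ with $A\cdot B\cdot E_i<0$.
Then $\cO_{E_i}(B+M)$ has no sections, so every section of $\cO_B(B+M)$
comes from $\cO_{B-E_i}(B-E_i+M)$. We conclude by induction on $B$.
\end{proof}

We say that $B\in4L$ is {\it large} for a modification $J$ of $V$
if $\Ext^2(V(B),J)=0$. By (i) this implies $J\subset V(B)$.

\begin{lemma}\label{lem:bounded}
Let $V$ and $V'$ be admissible bundles.
\\
{\rm (i)} Among the charges of modifications of $V$ with $\ell(\gamma)$ below a given bound,
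only finitely many pairs $(D,\beta)$ occur, and $n$ is bounded below.
\\
{\rm (ii)} For given $\gamma$ and $k\gg0$, we have $\Ext^2(V'(kB_0),J)=0$
for all modifications $J$ of $V$ of charge $\gamma$.
\\
The bounds depend on $V$ and $V'$ only through their constituents.
\end{lemma}
\begin{proof}
The bundle $V$ has a filtration whose quotients have the form $I_C\otimes\cL$,
with $\cL$ a line bundle and $C$ as above or empty.
It induces a filtration of $J$ by modifications of these quotients.
A modification of $I_C\otimes\cL$ has the form $I\otimes\cL(F)$,
where $F\in L$, $I\subset I_C$, and $I_C/I$ is compact of dimension at most one.
If $\beta'$ is the class of $I_C/I$, it changes $(D,\beta)$ by
\begin{equation}\label{change}
\big(F,~\beta'-F\,c_1(\cL)-\tfrac12F^2\big)~.
\end{equation}
Since $\beta'$ is effective, eq.\eqref{negativity} shows that a bound on $\ell$
leaves finitely many choices of $F$ and $\beta'$ for each quotient.
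For fixed $\beta'$ the number $\chi(I_C/I)$ is bounded below, and
for each value the sheaves $I$ form a bounded family.
This gives (i), and (ii) follows from Lemma \ref{lem:vanishing}.
\end{proof}
In particular the modifications of charge $\gamma$ are parametrized by
a closed subset of a Quot scheme of finite type.

\subsection{Behrend weights}
Let $\mathfrak{M}$ be the stack of coherent sheaves on $Y$ with proper support,
and let $\nu$ be its Behrend function \cite{Behrend,JS}.
Choose $\sigma:\Gamma_c\to\{\pm1\}$ with
$\sigma(\gamma+\gamma')=(-1)^{\langle\gamma,\gamma'\rangle}\sigma(\gamma)\sigma(\gamma')$,
and with $\sigma=1$ on the isotropic direct summand $\{D=0\}$.
For compact $T$ put $w(T)=\sigma(\gamma(T))\,\nu(T)$. Then
\begin{gather}
w(T_1\oplus T_2)=w(T_1)\,w(T_2)~,\label{JS1}\\
\int_{\PP\Ext^1(T_2,T_1)}w-\int_{\PP\Ext^1(T_1,T_2)}w
=\big(\ext^1(T_2,T_1)-\ext^1(T_1,T_2)\big)\,w(T_1)\,w(T_2)~,\label{JS2}
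\end{gather}
where $w$ is evaluated on the middle term of the extension.
These are the identities of \cite[Theorem 5.11]{JS}, stated there for projective threefolds.
They hold on $Y$ by the argument given in \cite[\S 2]{Toda} (see also \cite{Bu}).
Indeed $\mathfrak{M}$ is the truncation of a $(-1)$-shifted symplectic stack \cite{BD}.
So by \cite{AHR,BBBJ} it has a minimal chart at $T_1\oplus T_2$ which is the critical locus
of a function invariant under the scaling of $T_1$,
and this is all that the proof in \cite[\S 10]{JS} uses.

Let $J_1,J_2$ be modifications of bundles $V_1,V_2$. Take $B\in4L$ such that
$\Ext^2(V_i(B),J_j)=0$ for all $i,j$, and put $W_i=V_i(B)$ and $T_i=W_i/J_i$.
Represent $\Ext^1(V_2,V_1)$ by a linear space of \v{C}ech cocycles.
Each element $\epsilon$ then defines an extension $V_{\epsilon}$, and we put
$W_{\epsilon}=V_{\epsilon}(B)$.
Let $\HH_{21}$ be the set of pairs $(\epsilon,J)$, where $J\subset W_{\epsilon}$
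is a subsheaf with $J\cap W_1=J_1$ and with image $J_2$ in $W_2$.
Write $h(V_2,V_1)=\ext^1(V_2,V_1)-\ext^2(V_2,V_1)$.

\begin{lemma}\label{lem:H}
The set $\HH_{21}$ is a vector space, and $(\epsilon,J)\mapsto W_{\epsilon}/J$ is a linear
surjection onto $\Ext^1(T_2,T_1)$. Its kernel has dimension
$h(V_2,V_1)+\chi(W_2,T_1)-\hom(T_2,T_1)$.
\end{lemma}
\begin{proof}
To give $J$ is to split the extension of $J_2$ by $T_1$ induced by $\epsilon$,
that is, to give a cochain whose coboundary is the image of $\epsilon$.
This is a linear condition. With a suitable choice of signs we obtain
a commutative diagram with exact rows
$$
\begin{CD}
\Hom(J_2,T_1)@>>>\HH_{21}@>>>\Ext^1(W_2,W_1)@>>>\Ext^1(J_2,T_1)\\
@|@VVV@VV{\varphi}V@|\\
\Hom(J_2,T_1)@>>>\Ext^1(T_2,T_1)@>>>\Ext^1(W_2,T_1)@>>>\Ext^1(J_2,T_1)
\end{CD}
$$
in which the first arrow of the top row is injective.
Since $\Ext^2(W_2,J_1)=0$, the map $\varphi$ is onto and $\Ext^2(W_2,W_1)\cong\Ext^2(W_2,T_1)$.
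Hence the second vertical map is onto, and its kernel is an extension of
$\ker\varphi$ by $\Hom(W_2,T_1)/\Hom(T_2,T_1)$. The dimension follows.
\end{proof}

\begin{lemma}\label{lem:weight}
Let $J$ be a modification of a bundle $V$. The number $w(J):=w(V(B)/J)$
is the same for all large $B$. Moreover $w(J(F))=w(J)$ for $F\in4L$.
\end{lemma}
\begin{proof}
Put $W=V(B)$ and $T=W/J$. As $\ext^1(V,V)$ is finite, $V$ has a miniversal formal deformation.
Let $R_J$ be the complete local ring which pro-represents the flat deformations
of the quotient $W\to T$, with $V$ moving in this miniversal family.
Its tangent space is the space $\HH_{21}$ for $J_1=J_2=J$.
The ring $R_J$ does not depend on $B$. Indeed, for $B'\geq B$ we have
$\Hom(J,V(B')/W)=0$ by Lemma \ref{lem:vanishing}, so a deformation
of $J$ inside the deformed $V(B')$ stays inside the deformed $W$.

The map from $\mathrm{Spf}\,R_J$ to the deformation functor of $T$ is smooth.
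To see this, suppose that $T$ has been lifted over a small extension.
The obstruction to lifting $W$ maps to zero under
$\Ext^2(W,W)\cong\Ext^2(W,T)$, so $W$ lifts.
The obstruction to lifting the map lies in $\Ext^1(W,T)$,
and is removed by changing the lift of $W$, because $\varphi$ is onto.

The Behrend function depends only on the completed local ring, and
under a smooth map it changes by the parity of the relative dimension.
A minimal chart of $\mathfrak{M}$ at $T$ has relative dimension $\hom(T,T)$.
So Lemma \ref{lem:H} gives
\begin{equation}\label{wJ}
w(T)=\sigma(\gamma(T))\,(-1)^{h(V,V)+\chi(W,T)}\,\nu(R_J)~.
\end{equation}
By eq.\eqref{parity} the sign is independent of $B\in4L$.
For the last statement, $B+F$ is large for $J(F)$ and the quotient is $T(F)$.
We have $\nu(T(F))=\nu(T)$, and $\sigma$ is unchanged by eq.\eqref{parity}.
\end{proof}

\section{Partition functions}\label{sec:partition}
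\subsection{Definition and initial forms}
Write $e^{\gamma}=s^my^Dq^{\beta}x^n$. For a weight $\ell$, let $\mathcal{N}_{\ell}$
be the ring of Laurent polynomials in $s$ whose coefficients are series
$\sum c_{D,\beta}(x)\,y^Dq^{\beta}$. Here each $c_{D,\beta}$ is a formal Puiseux series,
and only finitely many exponents $(D,\beta)$ occur below any given value of $\ell$.
The least value of $\ell$ on the exponents of $g$ is a valuation $v_{\ell}(g)$,
and the terms which attain it make up the initial form $\ini_{\ell}g$.
Both notions extend to fractions. The Poisson bracket is
$$
\{e^{\gamma},e^{\gamma'}\}=\langle\gamma,\gamma'\rangle\,e^{\gamma+\gamma'}~.
$$

\begin{definition}
The {\it partition function} of an admissible bundle $V$ is
$$
\sZ_V=\int w(J)\,e^{\gamma(J)}~,
$$
where $J$ runs over the modifications of $V$. We put $\sZ=\sZ_{\cO}$, with the charge $\gamma_0$.
\end{definition}
By Lemmas \ref{lem:bounded} and \ref{lem:weight},
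$\sZ_V$ lies in every $\mathcal{N}_{\ell}$ and is invariant under $\tau_F$ for $F\in4L$.

Let $I_{n,\beta}$ be the integral of the Behrend function of the Hilbert scheme of $Y$
over the subschemes supported in $Y_0$ of class $\beta$ and Euler characteristic $n$. Write
$$
\sum_{n,\beta}(-1)^nI_{n,\beta}\,q^{\beta}x^n=Z_0(x)\,Z(q,x)~,
$$
where $Z_0(x)=1+O(x)$ is the part with $\beta=0$.
Let $Z(qx^D,x)$ denote the result of the substitution $q^{\beta}\mapsto q^{\beta}x^{D\cdot\beta}$.

\begin{lemma}\label{lem:line}
For a line bundle $\cL$ we have
$$
\sZ_{\cL}=Z_0(x)\sum_{F\in L}\pm\,e^{\gamma(\cL(F))}\,Z(qx^{c_1(\cL)+F},x)~,
$$
where the sign depends only on $F$ modulo $4L$ and is $+$ for $F=0$.
\end{lemma}
\begin{proof}
Let $J=I\otimes\cL(F)\subset W=\cL(B)$. A flat deformation of $J$ is the product
of its determinant and the ideal of a flat family of subschemes \cite[Lemma 6.13]{Kollar}.
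The subsheaf $\cL(F)\subset W$ is rigid, since $H^1(\cO)=0$ and $H^0(\cO(B-F))=H^0(\cO)$.
So $R_J$ is the completed local ring of the Hilbert scheme at $I$.
The sheaf $T$ is an extension of $T'=W/\cL(F)$ by $\cL(F)\otimes\cO/I$.
Hence the sign in eq.\eqref{wJ} is
$\sigma(\gamma(T'))(-1)^{\chi(W,T')}(-1)^{\chi(\cO/I)}$.
Now use eq.\eqref{parity}.
\end{proof}

\begin{lemma}\label{lem:leading}
Let $\ell$ be a weight such that $\ell(\alpha_F)\geq0$ for all $F\in L$.
Then the exponents $(D,\beta')$ of $\ini_{\ell}\sZ_{V_{\beta}}$ are among those of
$\gamma(V_{\beta})+\alpha_F+\alpha_{F'}$ with $\ell(\alpha_F)=\ell(\alpha_{F'})=0$.
The part with $D=0$ is $Z_0(x)^2e^{\gamma(V_{\beta})}$.
\end{lemma}
\begin{proof}
Put $V=V_{\beta}$. By eqs.\eqref{serre}, \eqref{change}, every modification satisfies
$\ell(\gamma(J))\geq\ell(\gamma(V))$, with equality only for the stated exponents.
If moreover $D=0$, then $F=F'=0$ by eq.\eqref{negativity},
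so $J$ is an extension of subsheaves of finite colength in $\cO$ and $I_C$.
Both have colength supported on an affine set in $\cO$, and $H^2(V^{\vee})=H^2(V)=0$.
Hence $B=0$ is large for $J$. These modifications are therefore exactly the kernels
of the compact quotients $V\to T$ of finite length, with weight $w(T)$.
Stratify $Y_0$ so that $V$ is trivial near each stratum.
By eq.\eqref{JS1} the count of such quotients is the same as for $\cO\oplus\cO$.
Passing to the fixed points of the scaling of one summand and using eq.\eqref{JS1} again,
we obtain $Z_0(x)^2$. As this is nonzero, the lower bound on $\ell$ is attained.
\end{proof}

Gromov--Witten theory enters only through the following known result.
\begin{theorem}[\cite{Bridgeland,Pardon}]\label{thm:MNOP}
The coefficient of each $q^{\beta}$ in $Z(q,x)$ is a rational function of $x$, and
$\log Z(q,e^{\hbar})+\Fq/\hbar^2$ has coefficients holomorphic at $\hbar=0$.
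\end{theorem}
\begin{proof}
Pardon's theorem \cite[Theorem 1.7]{Pardon} applies to any compactly supported
class on the space of one-cycles of a Calabi--Yau threefold, and
the cycles of class $\beta$ in $Y$ form a compact space.
It says that the stable pair series $\sum(-1)^nP_{n,\beta}\,q^{\beta}x^n$ has coefficients
rational in $x$, and equals $\exp(\sum N_{g,\beta}\,u^{2g-2}q^{\beta})$ at $x=e^{iu}$.

That this series equals $Z$ is the DT/PT correspondence \cite{Bridgeland}.
Since it is stated there for projective threefolds, we recall why the proof applies.
In the Hall algebra of compact sheaves of dimension at most one, there is an identity
$\mathcal{H}*1_0=\mathcal{H}_0*1_0*\mathcal{H}^{\#}$.
Here $\mathcal{H}$, $\mathcal{H}_0$, $\mathcal{H}^{\#}$ and $1_0$ parametrize
subschemes, finite subschemes, stable pairs and sheaves of finite length.
This identity and Joyce's no-poles theorem for $\log1_0$ \cite[\S 6]{Bridgeland}
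do not use the Calabi--Yau condition, and can be read on a smooth compactification of $Y$.
By eqs.\eqref{JS1}, \eqref{JS2}, integration of $\nu$ is multiplicative and kills
Poisson brackets, so it is invariant under conjugation by $1_0$.
Finally, the Behrend function at a subscheme or a stable pair $\cO\to T$
is $(-1)^{\chi(T)}\nu(T)$ \cite[Theorem 3.1]{Bridgeland}. This too holds on $Y$.
Multiply the section by a general section of a very ample $A$ with $H^1(T(A))=0$.
The deformations of the new pair are smooth of relative dimension $A\cdot\beta$ over those of the
old one, and smooth of relative dimension $\chi(T)+A\cdot\beta$ over $\mathfrak{M}$.
\end{proof}

\subsection{The exchange relation}
\begin{proposition}\label{prop:exchange}
For admissible bundles $V_1,V_2$ we have
$$
\{\sZ_{V_1},\sZ_{V_2}\}-\kappa\,\sZ_{V_1}\sZ_{V_2}
=\int_{\PP\Ext^1(V_2,V_1)}\sZ_{V_{\epsilon}}-\int_{\PP\Ext^1(V_1,V_2)}\sZ_{V_{\epsilon}}~,
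$$
where $\kappa=\langle\gamma(V_1),\gamma(V_2)\rangle-h(V_2,V_1)+h(V_1,V_2)$.
\end{proposition}
\begin{proof}
Fix $\gamma$. By Lemma \ref{lem:bounded}, one $B$ satisfies the hypothesis of
Lemma \ref{lem:H} for all pairs $(J_1,J_2)$ with $\gamma(J_1)+\gamma(J_2)=\gamma$.
Consider the pairs $(\epsilon,J)$, where $\epsilon\in\Ext^1(V_2,V_1)$ and $J$ is
a modification of $V_{\epsilon}$ of charge $\gamma$.
They form a constructible family of the vector spaces $\HH_{21}$ over the set of such $(J_1,J_2)$.
The scaling of $V_1$ gives an action of $\C^*$, which is scalar multiplication on each $\HH_{21}$.
Let $S_{21}$ be the integral of $w(J)$ over the set of free orbits.
Define $S_{12}$ in the same way with the indices exchanged.

The orbits with $\epsilon=0$ are the same for $S_{21}$ and $S_{12}$.
So $S_{21}-S_{12}$ is the coefficient of $e^{\gamma}$ on the right hand side.

On the other hand, by Lemma \ref{lem:H},
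$$
\int_{\PP\HH_{21}}w=\int_{\PP\Ext^1(T_2,T_1)}w+
\big(\dim\HH_{21}-\ext^1(T_2,T_1)\big)\,w(T_1\oplus T_2)~.
$$
By eqs.\eqref{JS1}, \eqref{JS2}, the pair $(J_1,J_2)$ therefore contributes
$(\dim\HH_{21}-\dim\HH_{12})\,w(J_1)w(J_2)$ to $S_{21}-S_{12}$.
By Lemma \ref{lem:H} and Serre duality,
\begin{equation}\nonumber
\begin{split}
\dim\HH_{21}-\dim\HH_{12}
&=h(V_2,V_1)-h(V_1,V_2)+\chi(W_2,T_1)-\chi(W_1,T_2)+\chi(T_1,T_2)\\
&=\langle\gamma(J_1),\gamma(J_2)\rangle-\kappa~.
\end{split}
\end{equation}
Integrating over $(J_1,J_2)$ gives the coefficient of $e^{\gamma}$ on the left hand side.
\end{proof}

Let $\mathcal{R}\subset\bigcap_{\ell}\mathcal{N}_{\ell}$ be the Poisson algebra generated
by all $\sZ_V$ and by $x^a$ ($a\in\Q$). It is graded by the rank $m$ and
by the class of $D$ in $P/L$. Each element is invariant under $4L$,
and has its exponents in a finitely generated group.
For a line bundle $\cL$ define a derivation of $\mathcal{R}[\sZ_{\cL}^{-1}]$ by
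$$
\delta_{\cL}\,g=\sZ_{\cL}^{-1}\{\sZ_{\cL},g\}~,\qquad\delta=\delta_{\cO}~.
$$

\begin{proposition}\label{prop:finite}
Every element of $\mathcal{R}$ is annihilated by a nonzero polynomial in $\delta_{\cL}$
with complex coefficients.
\end{proposition}
\begin{proof}
Since $\delta_{\cL}$ is a derivation of both the product and the bracket,
the elements with this property form a Poisson subalgebra. It contains $x^a$,
as $\delta_{\cL}x^a=-ax^a$.

We claim that $\sZ_V$ is annihilated by a polynomial which depends only on
$\langle\gamma(\cL),\gamma(V)\rangle$ and on the four numbers
$\ext^i(V,\cL)$, $\ext^i(\cL,V)$ ($i=1,2$).
Let $V_{\epsilon}$ be a non-split extension of $V$ by $\cL$ or of $\cL$ by $V$.
Since $\Ext^1(\cL,\cL)=\Ext^2(\cL,\cL)=0$, passing from $V$ to $V_{\epsilon}$
lowers one of the two numbers with $i=1$ and leaves the other data unchanged.
By induction on their sum, one polynomial $\mathsf{p}(\delta_{\cL})$ annihilates
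all the $\sZ_{V_{\epsilon}}$. It also annihilates their integrals.
Indeed, for general $\ell$ the series $\sZ_{\cL}$ is invertible in $\mathcal{N}_{\ell}$,
and by the uniform bounds of Lemma \ref{lem:bounded} each coefficient of
$\mathsf{p}(\delta_{\cL})\sZ_{V_{\epsilon}}$ is a fixed finite linear combination
of coefficients of $\sZ_{V_{\epsilon}}$.
As $\delta_{\cL}\sZ_{\cL}=0$, Proposition \ref{prop:exchange} gives
$\mathsf{p}(\delta_{\cL})(\delta_{\cL}-\kappa)\sZ_V=0$.
\end{proof}

\section{A bound on leading exponents}\label{sec:bound}
\subsection{Walls}
Fix a weight $\ell_0=(\omega_0,\eta_0)$ which is injective on $P\oplus P_{\Q}^{\vee}$,
with $\eta_0$ so small that $\ell_0(\alpha_F)>0$ for $F\neq0$.
The exponent $(D,\beta)$ of $\ini_{\ell_0}g$ is called the {\it leading exponent} of $g$.

Call $0\neq F\in L$ a {\it wall vector} if there is a weight $\ell=(\omega_0,\eta)$ such that
\begin{equation}\label{wall}
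\ell(\alpha_F)=0~,\qquad\ell(\alpha_{F'})>0\quad(F'\neq0,F)~.
\end{equation}
The wall vectors are the normals of the facets of the Voronoi cell of the positive definite
form $-\omega_0\cdot F^2$, so they span $L_{\R}$.

Let $\ell$ be any weight satisfying eq.\eqref{wall}. By Lemma \ref{lem:line},
$\ini_{\ell}\sZ=Z_0\,e^{\gamma_0}(1+X)$ with $X=\pm e^{\alpha_F}$.
We treat $X$ and $x$ as independent variables.
The derivation $\delta$ does not lower $v_{\ell}$, and on initial forms it acts by
\begin{equation}\label{delta-wall}
e^{\gamma}p(X,x)\longmapsto e^{\gamma}\Big(-x\partial_x+aX\partial_X
+\langle\alpha_F,\gamma\rangle\frac{X}{1+X}
+\langle\gamma_0,\gamma\rangle+m\,x\partial_x\log Z_0\Big)p~,
\end{equation}
where $a=\langle\gamma_0,\alpha_F\rangle$ and the last three terms act by multiplication.
If $p$ has order $o$ at $X=-1$, its image has order exactly $o-1$,
unless $ao+\langle\alpha_F,\gamma\rangle=0$.

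\subsection{The bound}
\begin{proposition}\label{prop:bound}
Let $g_1,\ldots,g_d\in\mathcal{R}$ be homogeneous. If $g\neq0$ is a polynomial
of degree at most $k$ in $g_1,\ldots,g_d$, then the leading exponent of $g$ is $O(k)$.
The implied constant depends only on $g_1,\ldots,g_d$.
\end{proposition}
\begin{proof}
We may assume that $g$ is homogeneous. Its rank $m$ and its degree in $P/L$ are $O(k)$.

Choose a basis $D_1,\ldots,D_{\rho}$ of $P_{\R}$ as follows. The first $r$ elements
are wall vectors. The others are classes of line bundles $\cL_j$, twisted by elements of $L$
so that $\ini_{\ell_0}\sZ_{\cL_j}=Z_0\,e^{\gamma(\cL_j)}$.
By Proposition \ref{prop:finite} and the Leibniz rule, the following hold.
\begin{itemize}
\item[(a)] For $\cL=\cO$ and $\cL=\cL_j$, the element $g$ is annihilated by
a polynomial in $\delta_{\cL}$ whose roots are $O(k)$.
\item[(b)] There is an integer $k'=O(k)$ such that $\delta^ig\in\sZ^{-k'}\mathcal{R}$ for all $i\geq0$.
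\end{itemize}

Let $\ell=(\omega,\eta)$ vary in a compact set, and let $(D,\beta)$ be an exponent of $\ini_{\ell}g$.
Since $g$ is invariant under $4L$, the maps $\tau_{\pm4E_i}$ cannot lower its weight.
By eq.\eqref{twist} this means that $\omega\cdot E_i\cdot D=O(k)$.
So by eq.\eqref{negativity},
\begin{equation}\label{D-bound}
D=O(k)~.
\end{equation}
In particular a bounded change of $\eta$ changes $v_{\ell}(g)$ by $O(k)$.

Let $\Omega$ be a small closed box centered at $\omega_0$, with edges parallel to the $D_j$.
We claim that for each $\omega\in\Omega$ and each $j$, there are $\eta$ in a fixed compact set
and an exponent $(D,\beta)$ of $\ini_{(\omega,\eta)}g$ such that
\begin{equation}\label{beta-bound}
D_j\cdot\beta=O(k)~.
\end{equation}

First let $D_j=F$ be a wall vector. As $\Omega$ is small, we can choose $\eta$ so that
$\ell=(\omega,\eta)$ satisfies eq.\eqref{wall}.
Split $\ini_{\ell}g$ according to the classes of its exponents modulo that of $X$.
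The operator \eqref{delta-wall} respects this splitting.
Take one nonzero part $e^{\gamma}p(X,x)$, where $p$ is a polynomial in $X$ with $p(0,x)\neq0$.
By eq.\eqref{D-bound} its degree is $O(k)$, and hence so is its order at $X=-1$.
By (b), repeated application of \eqref{delta-wall} cannot bring this order below $-k'$.
Therefore $ao+\langle\alpha_F,\gamma\rangle=0$ for some $o=O(k)$.
Since $\langle\alpha_F,\gamma\rangle=F\cdot\beta+O(k)$, we obtain eq.\eqref{beta-bound}.

Next let $j>r$ and $\ell=(\omega,\eta_0)$. For $\cL=\cO$ and $\cL=\cL_j$ we have
$\ini_{\ell}\sZ_{\cL}=Z_0\,e^{\gamma(\cL)}$.
Let $e^{\gamma}$ be a monomial of $\ini_{\ell}g$ with the smallest power of $x$.
Its coefficient is multiplied by $\langle\gamma(\cL),\gamma\rangle$ at each application of $\delta_{\cL}$.
So this number is $O(k)$ by (a). Subtracting the two bounds, and using
$\langle\gamma(\cL_j)-\gamma_0,\gamma\rangle=D_j\cdot\beta+O(k)$, we obtain eq.\eqref{beta-bound} again.

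Put $\psi(\omega)=v_{(\omega,\eta_0)}(g)$. Let $\omega,\omega'\in\Omega$ differ by a multiple of $D_j$.
Evaluating the weight $(\omega',\eta_0)$ on the exponent just found for $\omega$ gives
$\psi(\omega')\leq\psi(\omega)+O(k)$.
Hence $\psi(\omega)-\psi(\omega_0)=O(k)$ on all of $\Omega$.
If $(D,\beta)$ is now the leading exponent of $g$, then
$$
(\omega-\omega_0)\cdot\beta\geq\psi(\omega)-\psi(\omega_0)\qquad(\omega\in\Omega)~.
$$
As $\omega_0$ is the center of $\Omega$, this gives $\beta=O(k)$.
\end{proof}

\section{Abelian functions from partition functions}\label{sec:limit}
\subsection{Notations}
Let $\FF$ be the field of series $\sum c_{D,\beta}\,y^Dq^{\beta}$ with
$c_{D,\beta}\in\C$, $D\in P$, $\beta\in P_{\Q}^{\vee}$, and with finitely many terms
below any value of $\ell_0$. Its Poisson bracket is given by
$\{y^D,q^{\beta}\}=(D\cdot\beta)\,y^Dq^{\beta}$.
Let $\Lambda\subset\FF$ be the subfield of series in $q$ alone.
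It is complete, with divisible value group and residue field $\C$,
hence algebraically closed. Put
$$
Q(F,D)=\exp(\partial_D\Pi_F)=q^{FD}\exp(\partial_D\partial_F\Fq)\in\Lambda^{\times}
\qquad(F\in L,~D\in P)~.
$$
This embeds $L$ in the torus $\Hom(P,\mathbb{G}_m)$ over $\Lambda$, whose characters are the $y^D$.
The form $Q$ is symmetric on $L$, and its valuation is definite by eq.\eqref{negativity}.
So $\Hom(L,\mathbb{G}_m)/L$ is an abelian variety \cite[Ch.6]{FvdP}, and
$$
G=\Hom(P,\mathbb{G}_m)/L~,\qquad G'=\Hom(P,\mathbb{G}_m)/4L
$$
are isogenous semi-abelian varieties over $\Lambda$, of dimension $\rho$ and toric rank $\rho-r$.

A {\it theta function of level} $m>0$ is a series $\sum a_Dy^D$ with $a_D\in\Lambda$,
with $D$ in one coset of $L$, and with
\begin{equation}\label{theta}
a_{D+mF}=Q(F,D)^{-1}Q(F,F)^{-m/2}\,a_D\qquad(F\in4L)~.
\end{equation}
Such series converge on the whole torus. For a given level and coset
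they form a finite-dimensional $\Lambda$-vector space.
The ratios of theta functions of equal level generate the function field $\Lambda(G')\subset\FF$.
With the signs of Lemma \ref{lem:line} for $\cL=\cO$, the series
$$
\theta=\sum_{F\in L}\pm\,Q(F,F)^{-1/2}\,y^F
$$
is a theta function of level one.

\subsection{The limit $x\to1$}
Let $\mathcal{P}\subset\mathcal{N}_{\ell_0}$ be the span of the elements $g/\sZ^m$
with $g\in\mathcal{R}$ of rank $m$. It is a Poisson algebra stable under $\delta$.

\begin{proposition}\label{prop:limit}
There is a homomorphism of Poisson algebras $\spe:\mathcal{P}\to\FF$ with $\spe(x^a)=1$
which has the following properties for homogeneous $g\in\mathcal{R}$ of rank $m>0$.
\\
{\rm (i)} $\bar{g}=\theta^m\spe(g/\sZ^m)$ is a theta function of level $m$,
for the same coset of $L$ as $g$.
\\
{\rm (ii)} For every $\ell=(\omega_0,\eta)$, the coefficients of
$\ini_{\ell}\big(g/(Z_0e^{\gamma_0})^m\big)$ continue holomorphically to $x=1$,
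and $\bar{g}$ equals the value of this initial form at $x=1$ plus terms of higher weight.
\end{proposition}
\begin{proof}
Write $\sZ=Z_0\,e^{\gamma_0}\Theta$, so that $\Theta=\sum_F\pm e^{\alpha_F}Z(qx^F,x)$.
On elements of rank zero,
$$
\delta=\delta_0+\{\log\Theta,-\}~,\qquad
\delta_0\big(c(x)\,y^Dq^{\beta}\big)=-\big(x\,c'(x)+(D\cdot\beta_0)\,c(x)\big)\,y^Dq^{\beta}~.
$$
All terms of $\log\Theta$ have positive $\ell_0$-weight. By Theorem \ref{thm:MNOP}
their coefficients are sums of rational functions times powers of $x$.
Fix a circular arc from $0$ to $1$ in the right half plane whose interior
avoids the countably many poles.

Let $h\in\mathcal{P}$. By Proposition \ref{prop:finite}, $\mathsf{p}(\delta)h=0$
for a nonzero polynomial $\mathsf{p}$. Thus each coefficient $c(x)$ of $h$ satisfies
an Euler equation
\begin{equation}\label{euler}
\mathsf{p}(-x\partial_x-D\cdot\beta_0)\,c=c_1~,
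\end{equation}
where $c_1$ is a linear differential expression in finitely many coefficients of lower weight.
By induction on the weight, every coefficient converges near $x=0$ and
continues along the interior of the arc.

Put $x=e^{\hbar}$, and let $\Psi$ be the Poisson automorphism which fixes $q$ and $x$ and
sends $y^D$ to $y^D\exp(\partial_D\Fq/\hbar)$. By Theorem \ref{thm:MNOP},
\begin{equation}\label{expansion}
\log Z(qx^F,x)-\log Z(q,x)+\partial_F\Fq/\hbar=-\tfrac12\,\partial_F^2\Fq+O(\hbar)~.
\end{equation}
So $\vartheta=\Psi(\Theta)/Z$ has coefficients holomorphic at $\hbar=0$,
and its value there is $\theta$. Evaluating on $y^D$ one finds that
$\Psi\delta_0\Psi^{-1}=\delta_0+\{\Fq/\hbar^2,-\}$. Hence
$$
\Psi\delta\Psi^{-1}=\delta_0+\big\{\log Z+\Fq/\hbar^2+\log\vartheta,~-\big\}~,
$$
and this operator has no pole at $\hbar=0$.
The coefficients of $\Psi(h)$ again satisfy equations of the form \eqref{euler},
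and $x=1$ is an ordinary point of the left hand side.
By the same induction they are holomorphic at $\hbar=0$.
We define $\spe(h)=\Psi(h)|_{\hbar=0}$. This is a Poisson homomorphism, as $x$ is central in rank zero.

Write $g=(Z_0e^{\gamma_0})^m\sum_Dg_D(q,x)\,y^D$. Then $\bar{g}$ is the value at $\hbar=0$ of
$$
\vartheta^m\,\Psi(g/\sZ^m)=\sum_Dg_D\,Z^{-m}\exp(\partial_D\Fq/\hbar)\,y^D~.
$$
The factor multiplying $g_D$ is $1$ plus terms of positive weight, which proves (ii).
The invariance of $g$ under $F\in4L$ says that $g_{D+mF}(q,x)$ equals
$q^{-FD-mF^2/2}g_D(qx^F,x)$ times a power of $x$.
By eq.\eqref{expansion} this becomes eq.\eqref{theta} at $\hbar=0$, which proves (i).
\end{proof}

Let $K$ be the field of fractions of $\spe(\mathcal{P})$.
It is a subfield of $\Lambda(G')$ closed under the Poisson bracket.

\begin{lemma}\label{lem:abhyankar}
For every field $K'$ with $\C\subset K'\subset K$, the transcendence degree of $K'$ over $\C$
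equals the rank of the group of leading exponents of $K'$.
\end{lemma}
\begin{proof}
Elements with linearly independent leading exponents are algebraically independent.
We prove the opposite inequality, first for $K$.

Let $h\in\mathcal{P}$ be a generalized eigenvector of $\delta$, with eigenvalue $\lambda$
and leading exponent $(D,\beta)$. Its leading coefficient is annihilated by a power of
$x\partial_x+D\cdot\beta_0+\lambda$. So it is a monomial in $x$, the number $\lambda$ is rational,
and $\spe(h)$ has the same leading exponent as $h$.
The element $x^{\lambda}h$ lies in the generalized kernel $\mathcal{C}$ of $\delta$.
Thus $\spe$ maps the algebra $\mathcal{C}$ onto $\spe(\mathcal{P})$ and preserves leading exponents on it.

Take finitely many elements of $\mathcal{C}$ and write them over a common denominator $\sZ^m$.
The leading exponents of the algebra which they generate span a lattice, say of rank $d$.
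By Proposition \ref{prop:bound}, the polynomials of degree at most $k$ in these elements
have $O(k^d)$ different leading exponents. The dimension of a finite-dimensional subspace of $\FF$
over $\C$ is the number of its leading exponents. So the image of this algebra
has transcendence degree at most $d$. This proves the lemma for $K$.

Elements of $K$ whose leading exponents are independent modulo those of $K'$
are algebraically independent over $K'$. So the equality for $K$ implies it for $K'$.
\end{proof}

\section{The mirror family}\label{sec:family}
\subsection{The base}
For $b\in\Hom(P,\Lambda)=\Lie G$, let $\xi_b$ be the $\Lambda$-linear derivation of $\FF$
given termwise by $\xi_b\,y^D=b(D)\,y^D$. On $\Lambda(G')$ these are the invariant vector fields.
We let $\partial_D$ act on $\FF$ with $y$ fixed. Put $K_0=K\cap\Lambda$.

\begin{lemma}\label{lem:base}
The field $K_0$ has transcendence degree $\rho$ over $\C$,
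and $K$ and $\Lambda$ are linearly disjoint over $K_0$.
\end{lemma}
\begin{proof}
Let $\mathcal{W}\subset\Der_{\C}(K,\FF)=\FF\otimes_K\Der_{\C}(K)$ be the $\FF$-span
of the restrictions of the $\xi_b$. By Lemma \ref{lem:abhyankar}, $K$ has a transcendence basis with
independent leading exponents. Its Jacobian matrix with respect to the $\xi_b$ and $\partial_D$
has full rank, as one sees from leading terms.
Hence these derivations span $\Der_{\C}(K,\FF)$, and $\mathcal{W}$ has codimension at most $\rho$.
We show that $\mathcal{W}$ is defined over $K$.

Consider the elements $f_{\beta}=\spe(\sZ_{V_{\beta}}/\sZ^2)\in K$ for $\beta\in\Sigma$.
By Lemma \ref{lem:leading} and Proposition \ref{prop:limit},
the leading term of $f_{\beta}$ is $q^{\beta}$, and
the $f_{\beta}$ span a finite-dimensional space over $\Lambda$.
Let $\mathcal{D}$ be the ring of $\C$-linear differential operators on $K$,
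and let $\mathcal{I}$ be the left ideal of operators which annihilate all the $f_{\beta}$.
Expanding in a $K$-basis of $\FF$, we see that $\FF\otimes_K\mathcal{I}$ consists of
all differential operators $K\to\FF$ which annihilate them.
Let $\mathrm{Ch}$ be the reduced zero set of the principal symbols of $\mathcal{I}$.
It is a cone in the dual of $\Der_{\C}(K,\FF)$, and it is defined over $K$.

The operators $1,\xi_b,\xi_b^2,\ldots$ are $\Lambda$-linear, so their restrictions
to the $\Lambda$-span of the $f_{\beta}$ are linearly dependent over $\FF$.
Thus a power of the symbol of $\xi_b$ vanishes on $\mathrm{Ch}$,
and $\mathrm{Ch}\subset\mathcal{W}^{\perp}$.

On the other hand, no nonzero polynomial in $\partial_{D_1},\ldots,\partial_{D_{\rho}}$
with coefficients in $\FF$ annihilates all the $f_{\beta}$, where $D_1,\ldots,D_{\rho}$ is a basis of $P$.
Otherwise its leading terms would give a nonzero complex polynomial vanishing on the
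Zariski dense set $\Sigma$. So the operators of order at most $j$ span a space of dimension at least
$\binom{j+\rho}{\rho}$ in $\mathcal{D}/\mathcal{I}$, and $\dim\mathrm{Ch}\geq\rho$.
We conclude that $\mathrm{Ch}=\mathcal{W}^{\perp}$. Therefore $\mathcal{W}$ has codimension $\rho$,
and $\mathcal{W}=\FF\otimes_K\mathcal{W}_0$ for a subspace $\mathcal{W}_0\subset\Der_{\C}(K)$.

The elements of $\mathcal{W}_0$ extend to $\Lambda$-linear derivations of $\FF$,
and their common kernel in $K$ is $K_0$. Suppose that $\sum a_i\lambda_i=0$ is a shortest
relation with $a_i\in K$, $a_1=1$, and $\lambda_i\in\Lambda$ independent over $K_0$.
Applying $\mathcal{W}_0$ shows that all $a_i$ lie in $K_0$, a contradiction.
This proves linear disjointness. By the Jacobian criterion in $\Lambda(G')$, we have
$\trdeg_{K_0}K=\trdeg_{\Lambda}K\Lambda=\dim\mathcal{W}$. Hence $\trdeg_{\C}K_0=\rho$.
\end{proof}

By Lemma \ref{lem:abhyankar} we can choose $u_1,\ldots,u_{\rho}\in K_0$
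with independent leading exponents. These will be the algebraic coordinates.
The differentials $du_i:D\mapsto\partial_Du_i$ form a basis of $\Lie G$, and
the corresponding vector fields
$$
\xi_i:=\xi_{du_i}=\{-,u_i\}
$$
preserve $K$.

\subsection{The fibers}
\begin{lemma}\label{lem:finite}
The extension $\Lambda(G')/K\Lambda$ is finite.
\end{lemma}
\begin{proof}
If not, a nonzero combination $\sum a_i\xi_i$ with $a_i\in\FF$ annihilates $K$.
Take a shortest one, with one coefficient equal to $1$.
Its commutators with the $\xi_j$ also annihilate $K$, so all $a_i$ lie in $\Lambda$.
Thus some $\xi_b\neq0$ annihilates $K$. Rescale $b$ so that the least valuation of its values is zero,
and let $\bar{b}:P\to\C$ be its constant term.

Suppose that $\bar{b}$ vanishes on $L$. Choose $\cL$ with $\bar{b}(c_1(\cL))\neq0$.
By Lemma \ref{lem:line}, $\spe(\sZ_{\cL}/\sZ)$ has a leading exponent with $D\in c_1(\cL)+L$,
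so $\xi_b$ does not annihilate it. This is a contradiction.

Hence $\bar{b}(F)\neq0$ for some wall vector $F$. Take $\ell=(\omega_0,\eta)$ as in eq.\eqref{wall}.
On initial forms $q^{\beta}p(X)$ of elements of $\Lambda(G')$,
the derivation $\xi_b$ acts as $\bar{b}(F)X\partial_X$.
So if an element of $K$ has such an initial form, then $p$ is constant.
Let $h=\sZ_{V_{\beta}}/\sZ^2$. By Lemma \ref{lem:leading},
$$
\ini_{\ell}h=q^{\beta}p~,\qquad p=\frac{1+p_1(x)X+p_2(x)X^2}{(1+X)^2}~.
$$
By eq.\eqref{delta-wall}, $\delta$ acts on $p$ as $\Delta-\partial_{\hbar}$, where
$$
\Delta=aX\partial_X+\lambda\frac{X}{1+X}~,\qquad\lambda=F\cdot\beta~.
$$
By Proposition \ref{prop:limit} (ii), $q^{\beta}(\Delta-\partial_{\hbar})^jp\,|_{\hbar=0}$
is either zero or the initial form of $\spe(\delta^jh)$. So it does not depend on $X$.
Setting $X=0$ shows that it is $q^{\beta}$ for $j=0$ and zero for $j>0$.
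As $\Delta$ and $\partial_{\hbar}$ commute, it follows that
$\partial_{\hbar}^3p\,|_{\hbar=0}=\Delta^3(1)$.
The left hand side has at most a double pole at $X=-1$.
The right hand side has a triple pole unless $\lambda\in\{0,a,2a\}$.
Since $\beta\in\Sigma$ is arbitrary, this is a contradiction.
\end{proof}

\begin{proposition}\label{prop:descent}
The semi-abelian variety $G$, with the basis $\xi_1,\ldots,\xi_{\rho}$ of its Lie algebra,
is defined over a finite extension $K_1\subset\Lambda$ of $\C(u_1,\ldots,u_{\rho})$.
\end{proposition}
\begin{proof}
It suffices to descend to the algebraic closure $\overline{K}_0\subset\Lambda$.
By Lemmas \ref{lem:base} and \ref{lem:finite}, $K\overline{K}_0$ is the function field
of a variety $\mathcal{X}$ of dimension $\rho$ over $\overline{K}_0$.
It carries the rational vector fields $\xi_i$, and there is a dominant rational map
$G'\dashrightarrow\mathcal{X}_{\Lambda}$ which respects them.
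Spread out $G'$, the $\xi_i$ and this map over a finitely generated $\overline{K}_0$-subalgebra of $\Lambda$,
and specialize at a general closed point. We obtain a semi-abelian variety $G''$ over $\overline{K}_0$,
a basis $\xi_i''$ of its Lie algebra, and a dominant rational map $G''\dashrightarrow\mathcal{X}$
taking $\xi_i''$ to $\xi_i$.

Restrict both maps to open sets where they are \'etale, and let $R\subset G'\times G''_{\Lambda}$
be the closure of a component of their fiber product.
It has dimension $\rho$, and the $\rho$ invariant vector fields $(\xi_i,\xi''_i)$ are tangent to it.
So its stabilizer has dimension $\rho$, and $R$ is a translate of a connected subgroup $R_0$
whose Lie algebra they span. The projections of $R_0$ to $G'$ and $G''_{\Lambda}$
are isogenies which match the bases.
An isogeny to or from a semi-abelian variety defined over $\overline{K}_0$
is itself defined over $\overline{K}_0$, because the torsion points are.
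Hence $R_0$, $G'$ and $G$ descend, together with their bases.
\end{proof}

\subsection{Convergence}\label{sec:proof}
\begin{lemma}\label{lem:GM}
There is an isomorphism $(H^2\oplus H^4)\otimes\Lambda\cong H^1_{\rm dR}(G/\Lambda)$
which sends $D\in P$ to $d\log y^D$, and under which $\nabla_D$ is
the Gauss--Manin derivative along $\partial_D$.
\end{lemma}
\begin{proof}
We may replace $G$ by $G'$. Its first de Rham cohomology is the space of
closed rational one-forms without residues on $G'$, modulo exact forms.
For $\phi\in L^{\vee}\otimes\Lambda$ put $\zeta_{\phi}=\xi_{\phi}\theta/\theta$,
using any extension of $\phi$ to $P$.
Translation by $F\in4L$ multiplies $\theta$ by $Q(F,F)^{1/2}y^F$, so it adds $\phi(F)$ to $\zeta_{\phi}$.
Thus $d\zeta_{\phi}$ is a closed rational form without residues.
Send $(D,\phi)$ to $d\log y^D+d\zeta_{\phi}$.
If this form is exact, its constant term in $y$ gives $D=0$.
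Then $\zeta_{\phi}$ is periodic, so $\phi=0$.
Both sides have dimension $\rho+r$, so the map is an isomorphism.

Lift $\partial_D$ to the derivation $\tilde{\partial}_D$ with
$\tilde{\partial}_D\,y^{D'}=\zeta_{D\circ D'}\,y^{D'}$.
Since $\partial_D\log Q(F,D')=(D\circ D')(F)$, it commutes with the translations by $4L$.
It therefore takes ratios of theta functions to such ratios, and preserves $\Lambda(G')$.
The Gauss--Manin derivative is the Lie derivative along this lift.
It sends $d\log y^{D'}$ to $d\zeta_{D\circ D'}$.
It sends $d\zeta_{\phi}$ to an exact form, as $\tilde{\partial}_D\zeta_{\phi}$ is periodic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The invariant forms dual to the $\xi_i$ are defined over $K_1$.
By Lemma \ref{lem:GM}, the quantities $\partial t_{\beta}/\partial u_i$ and
$\partial\Pi_F/\partial u_i$ are their values under horizontal functionals
$H^1_{\rm dR}(G/\Lambda)\to\Lambda[t]$, namely under
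$(D,\phi)\mapsto D\cdot\beta$ and $(D,\phi)\mapsto\partial_D\Pi_F+\phi(F)$.

The valuation of $K_1$ has rational rank $\rho=\trdeg_{\C}K_1$, so it is quasi-monomial
\cite[\S 3]{JM}. That is, a smooth model of $K_1$ has a point with local coordinates
$z_1,\ldots,z_{\rho}$ such that $z_j=q^{\beta_j}(1+\cdots)$, where
the $\beta_j$ are independent and $\omega_0\cdot\beta_j>0$.
We may assume that the singularities of the Gauss--Manin connection near this point lie in
$\{z_1\cdots z_{\rho}=0\}$.

Every element of $\Lambda$ can be expanded in rational powers of $z$.
Let $\Lambda_z\subset\Lambda$ consist of the products of a monomial and a convergent power series
in $\rho$ independent monomials of positive valuation, where monomials in $z$ may have rational exponents.
This is a field, since any finite set of monomials of positive valuation consists of
products of $\rho$ such monomials. It contains $K_1$.
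Define $\Lambda_q$ in the same way with $q$ in place of $z$.

The Gauss--Manin connection is regular with rational exponents \cite{Deligne,Katz}.
So it has a basis of horizontal functionals whose values on classes defined over $K_1$
lie in $\Lambda_z[\log z]$. This ring embeds in $\Lambda[t]$ by
$\log z_j=t_{\beta_j}+\log(z_j/q^{\beta_j})$, compatibly with the derivations.
It follows that $\partial t_{\beta}/\partial u_i$ and $\partial\Pi_F/\partial u_i$
lie in $\Lambda_z[\log z]$.
In particular the derivatives of $\log(z_j/q^{\beta_j})$ with respect to $z$ lie in $\Lambda_z$,
and hence so does this series itself. By the inverse function theorem, $\Lambda_z=\Lambda_q$.
In the same way $\partial_F\Fq\in\Lambda_q$. So these series converge absolutely at some point $t_0$,
and hence wherever $\mathrm{Re}(t_0-t)$ is nef.

Let $\mathcal{M}$ be a smooth variety with function field $K_1$. We take it so small that the $u_i$ are
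\'etale coordinates, that $G$ extends to a semi-abelian scheme $\mathcal{G}$ of constant toric rank,
and that the $\xi_i$ form a frame of $\Lie\mathcal{G}$.
Then $\xi_i\mapsto du_i$ is an algebraic isomorphism $\Lie\mathcal{G}\cong T^*\mathcal{M}$.
The inclusion $K_1\subset\Lambda_q$ defines a holomorphic map $\mu$ from an open subset of $P_{\C}$
to $\mathcal{M}$. It is a local isomorphism at a general point, because the $du_i$ are independent.

The theta functions with coefficients in $\Lambda_q$ give a second model of $(G,\xi_i)$ over $\Lambda_q$.
Its value at a general point $t$ of convergence is $\Hom(P,\C^*)/L$, formed with the value of $Q$ at $t$.
A semi-abelian variety with a basis of its Lie algebra has no nontrivial automorphism.
So the isomorphism over $\Lambda$ between the two models is defined over $\Lambda_q$,
and it can be evaluated on a nonempty open set $U$.
For $t\in U$ it identifies $\mathcal{G}_{\mu(t)}$ with $\Hom(P,\C^*)/L$,
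and $\xi_i$ with $du_i\in\Hom(P,\C)=T_t^*U$.
The period lattice of this group is spanned by the $2\pi i\,dt_{\beta}$ and by
the $\log Q(F,-)=d\Pi_F$.
\end{proof}

\subsection{Remarks on the mixed Frobenius structure}\label{sec:MFS}
The subspaces
$$
I_0=L_{\C}\oplus H^4~\subset~I_1=I_2=H^2\oplus H^4~\subset~I_3=H_{\C}
$$
are ideals for the quantum product. The pairing of $L_{\C}$ with $H^4=L^{\vee}_{\C}$
gives a metric $g_0$ on $I_0$, which is invariant because $\partial_F\Pi_{F'}=\partial_{F'}\Pi_F$.
On the other graded quotients $H_{\C}$ acts by scalars, so every metric is invariant.
If $Y$ is the canonical bundle of a del Pezzo surface,
these are the filtration and the metric $g_0$ of \cite[\S 6.3]{KM}.

By Corollary \ref{cor:main}, the mirror family accounts for these data.
The flag $I_0\subset I_1$ is the weight filtration of $H^1(\mathcal{G}_{\mu(t)})$.
The product \eqref{product} is the Kodaira--Spencer map,
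and the differentials of the flat coordinates are periods.
Up to a constant factor, the pairing which defines $g_0$ is given by the principal polarization of
$\Hom(L,\C^*)/L$. The period matrix of this abelian variety is
$$
\Big(-\frac{1}{2\pi i}\,\partial_{E_i}\Pi_{E_j}\Big)_{1\leq i,j\leq r}~.
$$
Every Siegel modular function of this matrix, where defined,
is therefore an algebraic function of $u_1,\ldots,u_{\rho}$.

\begin{remark}[on the scope of the theorem]
The theorem covers non-toric examples with any number of compact divisors,
such as the resolutions of $z_1^3+z_2^3+z_3^3+z_4^{3r}=0$.
Its conclusion depends only on intersection numbers and Gromov--Witten invariants,
but our proof does not treat non-isolated singularities directly.
We do not claim that the abelian varieties are Jacobians.
Nor do we show that the extension of $H^0$ by $H^2\oplus H^4$, which is algebraic
and regular by Corollary \ref{cor:main}, has rational monodromy over all of $\mathcal{M}$.
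\end{remark}

\begin{thebibliography}{99}
\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh,
{\it A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. {\bf 191} (2020).
\bibitem{Behrend} K.~Behrend,
{\it Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. {\bf 170} (2009).
\bibitem{BBBJ} O.~Ben-Bassat, C.~Brav, V.~Bussi and D.~Joyce,
{\it A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications},
Geom. Topol. {\bf 19} (2015).
\bibitem{BGM} M.~Bershtein, P.~Gavrylenko and A.~Marshakov,
{\it Cluster Toda chains and Nekrasov functions}, arXiv:1804.10145.
\bibitem{BD} C.~Brav and T.~Dyckerhoff,
{\it Relative Calabi--Yau structures II: shifted Lagrangians in the moduli of objects},
Selecta Math. {\bf 27} (2021).
\bibitem{Bridgeland} T.~Bridgeland,
{\it Hall algebras and curve-counting invariants}, J. Amer. Math. Soc. {\bf 24} (2011).
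\bibitem{Bu} C.~Bu,
{\it A motivic integral identity for $(-1)$-shifted symplectic stacks}, arXiv:2405.10092.
\bibitem{CC} P.~Caldero and F.~Chapoton,
{\it Cluster algebras as Hall algebras of quiver representations}, Comment. Math. Helv. {\bf 81} (2006).
\bibitem{CK} P.~Caldero and B.~Keller,
{\it From triangulated categories to cluster algebras}, Invent. Math. {\bf 172} (2008).
\bibitem{CKYZ} T.-M.~Chiang, A.~Klemm, S.-T.~Yau and E.~Zaslow,
{\it Local mirror symmetry: calculations and interpretations}, arXiv:hep-th/9903053.
\bibitem{Deligne} P.~Deligne,
{\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers},
Lecture Notes in Math. {\bf 163}, Springer, 1970.
\bibitem{DM} R.~Donagi and E.~Markman,
{\it Cubics, integrable systems, and Calabi--Yau threefolds}, Israel Math. Conf. Proc. {\bf 9} (1996).
\bibitem{ES} T.~Eguchi and K.~Sakai,
{\it Seiberg--Witten curve for the E-string theory}, J. High Energy Phys. (2002).
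\bibitem{FvdP} J.~Fresnel and M.~van der Put,
{\it Rigid analytic geometry and its applications}, Birkh\"auser, 2004.
\bibitem{FGZ} J.~Fu, S.~Guo and Q.~Zhang,
{\it The inverse local-relative correspondence and the Nekrasov--Shatashvili vanishing blowup equation},
arXiv:2610.39127.
\bibitem{HSW} M.-x.~Huang, K.~Sun and X.~Wang,
{\it Blowup equations for refined topological strings}, J. High Energy Phys. (2018).
\bibitem{IMS} K.~Intriligator, D.~R.~Morrison and N.~Seiberg,
{\it Five-dimensional supersymmetric gauge theories and degenerations of Calabi--Yau spaces},
Nuclear Phys. B {\bf 497} (1997).
\bibitem{JM} M.~Jonsson and M.~Musta\c{t}\u{a},
{\it Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier {\bf 62} (2012).
\bibitem{JS} D.~Joyce and Y.~Song,
{\it A theory of generalized Donaldson--Thomas invariants}, Mem. Amer. Math. Soc. {\bf 217} (2012).
\bibitem{Katz} N.~M.~Katz,
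{\it Nilpotent connections and the monodromy theorem: applications of a result of Turrittin},
Publ. Math. IH\'ES {\bf 39} (1970).
\bibitem{KKV} S.~Katz, A.~Klemm and C.~Vafa,
{\it Geometric engineering of quantum field theories}, Nuclear Phys. B {\bf 497} (1997).
\bibitem{Kollar} J.~Koll\'ar,
{\it Projectivity of complete moduli}, J. Differential Geom. {\bf 32} (1990).
\bibitem{KM10} Y.~Konishi and S.~Minabe,
{\it Local B-model and mixed Hodge structure}, arXiv:0907.4108.
\bibitem{KM} Y.~Konishi and S.~Minabe,
{\it Mixed Frobenius structure and local quantum cohomology}, arXiv:1405.7476.
\bibitem{Mochizuki} T.~Mochizuki,
{\it Twistor property of GKZ-hypergeometric systems}, arXiv:1501.04146.
\bibitem{NY} H.~Nakajima and K.~Yoshioka,
{\it Instanton counting on blowup. I}, Invent. Math. {\bf 162} (2005).
\bibitem{Nekrasov} N.~Nekrasov,
{\it Five-dimensional gauge theories and relativistic integrable systems}, Nuclear Phys. B {\bf 531} (1998).
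\bibitem{NO} N.~Nekrasov and A.~Okounkov,
{\it Seiberg--Witten theory and random partitions}, in: The unity of mathematics, Birkh\"auser, 2006.
\bibitem{Pardon} J.~Pardon,
{\it Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948, version of August 2025.
\bibitem{Shamoto} Y.~Shamoto,
{\it Mixed trTLEP-structures and mixed Frobenius structures}, arXiv:1512.08885.
\bibitem{Toda} Y.~Toda,
{\it Hall algebras in the derived category and higher-rank DT invariants}, Algebr. Geom. {\bf 7} (2020).
\bibitem{Zhao} L.~Zhao,
{\it Topological string blowup equations via stable pairs}, arXiv:2608.25397.
\end{thebibliography}

\end{document}
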